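\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}_2(\C)}
\newcommand{\B}{\mathcal B}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{\mathrm i}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\title[Borel singularities without flat connections]{Borromean rings and Borel singularities\\ without flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Borel singularities of the Ohtsuki series are conjectured to be Chern--Simons invariants of flat $\SL$ connections. We disprove this. Let $M$ be the rational homology sphere obtained by closing each cusp of the Borromean rings exterior with a marked twisted interval bundle over the Klein bottle. Every representation of $\pi_1(M)$ deforms into the quaternion group, so every Chern--Simons invariant is rational. Nevertheless the Borel transform has radius of convergence $8G$ and is singular at $\pm8\ii G$, where $G$ is Catalan's constant. The number $8G$ is the volume of the complete structure on the Borromean exterior. Its holonomy has the same boundary characters as a representation of the attached pieces, but does not extend over them. We reduce the Ohtsuki series to a single sum and locate the singularities by positivity. A residue calculation shows that the conjecture also fails for infinitely many integral homology spheres.
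\end{abstract}
\maketitle

\section{Introduction}

Perturbative Chern--Simons theory attaches a power series, usually divergent, to a rational homology sphere. The singularities of its Borel transform are expected to record the flat $\SL$ connections on the manifold. We show that this expectation is false. In the main example the dominant singularities are purely imaginary, although all flat connections have rational Chern--Simons invariants. The imaginary part is the volume of a hyperbolic piece whose holonomy cannot be continued to the closed manifold.

The conjecture was formulated by Garoufalidis~\cite{Gar}. It underlies the resurgent analysis of Gukov, Mari\~no and Putrov~\cite{GMP}, and a recent statement appears in~\cite[Remark~8.6]{Mos}. Andersen and Misteg{\aa}rd proved it for Seifert fibered homology spheres~\cite{AM}, starting from the integral of Lawrence and Rozansky~\cite{LR}. There is numerical support for hyperbolic surgeries~\cite{CDGG}.

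The closest earlier work is that of Gukov and Putrov~\cite{GP}. In a finite-dimensional integral model for plumbed manifolds, they observed that the Stokes phenomenon can require ``flat connections at infinity''. Theorem~\ref{thm:zhs} below proves this effect in an explicit family, and the observation of the effect is theirs. Plumbed manifolds have no hyperbolic pieces, and their critical values are real. Theorem~\ref{thm:main} is of a different kind. Its singularities carry a volume that no flat connection has, and they determine the growth of the perturbative coefficients.

\subsection{The series and the Chern--Simons comparison}

For a rational homology sphere $Y$, let $\tau_Y\in\Q[[q-1]]$ be the Ohtsuki series~\cite{Oht}, whose definition is recalled in Section~\ref{sec:sum}. Up to normalization it is the $\mathfrak{sl}_2$ reduction of the LMO invariant~\cite{Oht2}. Put $q=e^h$. The Borel transform of a series $\varphi=\sum a_nh^n$ is
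\[
 \B\varphi(\xi)=\sum_{n\ge0}a_n\frac{\xi^n}{n!}.
\]

A representation $\rho\colon\pi_1(Y)\to\SL$ has a Chern--Simons invariant $\cs(\rho)\in\C/\Z$. We use two standard properties~\cite{CS}. The invariant is constant along paths of representations. It is also the value on $\rho_*[Y]$ of a class in the cohomology $H^3(\SL;\C/\Z)$ of the discrete group. Hence it is preserved by pullback along degree-one maps, and it is killed by $|\Gamma|$ if $\rho$ factors through a finite group $\Gamma$. In this normalization $4\pi^2|\operatorname{Im}\cs(\rho)|$ is the unsigned volume of $\rho$. Set
\[
 \Lambda(Y)=\{\pm4\pi^2(\cs(\rho)+k):\ \rho\colon\pi_1(Y)\to\SL,\ k\in\Z\}.
\]
Both signs are included, so orientation conventions play no part.

\begin{conjecture}[\cite{Gar}]\label{conj}
The germ $\B\tau_Y$ continues analytically along every path that leaves $0$ and then stays in $\C\setminus\Lambda(Y)$.
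\end{conjecture}

The usual changes of normalization do not affect this statement.

\begin{lemma}\label{lem:unit}
If $u(h)$ is a nonzero convergent series, then $\B\varphi$ and $\B(u\varphi)$ continue along the same paths from $0$.
\end{lemma}
\begin{proof}
Multiplication by $h$ corresponds to integration from $0$, so assume $u(0)\ne0$. Then $\B(u\varphi)$ is $u(0)\B\varphi$ plus the convolution of $\B\varphi$ with the entire function $(\B u)'$. The convolution integral can be taken along the given path. The same argument applies to $1/u$.
\end{proof}

\subsection{The two theorems}

Let $X$ be the exterior of the Borromean rings, with meridians $\mu_i$ and preferred longitudes $\lambda_i$. Let $N$ be the orientable twisted interval bundle over the Klein bottle. Its group is $\langle a,b\mid a^2b^2=1\rangle$, with peripheral subgroup generated by $ab$ and $a^2$. Attach three copies of $N$ to $X$ by
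\begin{equation}\label{eq:glue}
 \mu_i=(a_ib_i)^{\pm1},\qquad \lambda_i=a_i^{\pm2}\qquad(i=1,2,3),
\end{equation}
and call the result $M$. The surgery diagram in Section~\ref{sec:mark} fixes the signs, which the proofs do not use. We have $H_1(M;\Z)=(\Z/2)^6$. Write
\[
 \{x\}=q^{x/2}-q^{-x/2},\qquad \{k\}!=\prod_{j=1}^k\{j\},\qquad
 \Omega_k=\prod_{j=0}^k\bigl(2+q^{j+1/2}+q^{-j-1/2}\bigr),
\]
and let $G=\sum_{n\ge0}(-1)^n/(2n+1)^2$.

\begin{theorem}[An imaginary dominant singularity]\label{thm:main}
The manifold $M$ has the following properties.
\begin{enumerate}
\item Its Ohtsuki series is
\begin{equation}\label{eq:series}
 \tau_M=\sum_{k\ge0}\frac{(\{k\}!)^2\,\{2k+1\}!}{\{1\}\,\Omega_k^{3}}
 =\frac1{64}\Bigl(1-\frac3{16}h^2+\frac{29}{256}h^4-\cdots\Bigr).
\end{equation}
\item The series $\B\tau_M$ has radius of convergence $8G$, and $\pm8\ii G$ are singular points.
\item Every representation $\pi_1(M)\to\SL$ deforms to one with image in the quaternion group of order eight. Hence $\Lambda(M)\subset\frac{\pi^2}2\Z$.
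\end{enumerate}
In particular Conjecture~\ref{conj} is false.
\end{theorem}

The complete hyperbolic structure on $X$ consists of two regular ideal octahedra and has volume $8G=7.3277\ldots$. The Ohtsuki coefficients of $M$ therefore grow at a rate fixed by a volume, while every flat connection on $M$ has volume zero. The singularities lie on the principal sheet. They are not sums or differences of elements of $\Lambda(M)$ either.

Restricting the conjecture to integral homology spheres does not repair it. For $r\ge2$ put $R=r(r+1)$. Let $Y_r$ be surgery on the zero-framed trefoil of~\eqref{eq:trefoil} together with two meridian circles of framings $r$ and $-r-1$.

\begin{theorem}[Integral homology spheres]\label{thm:zhs}
The $Y_r$ are pairwise distinct integral homology spheres. A branch of $\B\tau_{Y_r}$ is singular at
\[
 \xi_*=-4\pi^2\Bigl(\frac{25}{24}+\frac1{4R}\Bigr).
\]
Every Chern--Simons invariant of $Y_r$ is rational, with denominator dividing $24(36R^2-1)$. Conjecture~\ref{conj} fails for $Y_r$ whenever $R$ has a prime factor $\ell\ge5$.
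\end{theorem}

\subsection{Selection of the complete cusp}

The guiding idea comes from the disproof of the AJ conjecture by Li, Li and Sun~\cite{LLS}. For a Whitehead double of a torus knot, they show that the colored Jones recurrence retains the curve on which the axis cusp of the pattern is complete. The character variety loses that curve, because the Seifert companion forces a filling of the cusp. Zheng's asymptotic formula for these knots is an earlier trace of the complete structure~\cite{Zheng}. We use the same mechanism for a closed manifold, without the operator results of~\cite{LLS}.

The difficulty is that a Borel singularity is much harder to reach than a factor of a recurrence. We choose the Seifert piece so that the complete cusp gives the \emph{nearest} singularity. On the quantum side, $N$ evaluates a generating function of colored Jones polynomials at $-1$, the longitude eigenvalue of the complete cusp. On the classical side, $N$ forces the meridian or the longitude to be central. With all three cusps closed in this way the resulting series has coefficients of one sign in the variable $-\ii h$, so no cancellation has to be controlled.

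Section~\ref{sec:mark} fixes the gluing. Sections~\ref{sec:sum}, \ref{sec:radius} and~\ref{sec:classical} prove the three parts of Theorem~\ref{thm:main} in order. Section~\ref{sec:zhs} proves Theorem~\ref{thm:zhs}.

\section{Identifying the marked pieces}\label{sec:mark}

Both families are defined by surgery diagrams, so that the quantum and classical calculations refer to the same manifolds. Let $V$ be a tubular neighborhood of a link component $K$, with preferred pair $(\mu,\lambda)$. Place parallel meridian circles of $K$ inside $V$.

\begin{lemma}\label{lem:pieces}
Perform zero surgery on $K$.
\begin{enumerate}
\item Suppose there is one meridian circle, and remove a neighborhood $V'$ of it. Then $V\setminus V'$ becomes a product $T^2\times I$, which exchanges meridians and longitudes up to sign.
\item Suppose there are two meridian circles, and perform surgery on them with framings $f_1,f_2$. Then $V$ is replaced by a Seifert space $W(f_1,f_2)$ over the disk, with
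\[
 \pi_1=\langle a,b,t\mid t\text{ central},\ a^{f_1}t=b^{f_2}t=1\rangle,
 \qquad \mu=t,\quad\lambda=(ab)^{-1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The exterior in $V$ of $K$ and the meridian circles is the product of a planar surface and a circle. The circle factor $t$ is the meridian of $K$ and the longitude of each meridian circle. The boundary curves of the planar surface are $\lambda$, the longitude of $K$, and the meridians of the meridian circles. Zero surgery on $K$ caps the second of these curves. This proves (1). In (2) the remaining surgeries add the two displayed relations.
\end{proof}

The space $W(2,-2)$ is $N$. Given a zero-framed link $L$ with zero linking numbers, add a zero-framed meridian circle $U_i$ to each component. Then add two meridian circles of $U_i$ with framings $2$ and $-2$. Let $M_L$ be the surgered manifold. By Lemma~\ref{lem:pieces}, it is the exterior of $L$ with a copy of $N$ attached to each boundary torus as in~\eqref{eq:glue}. For the Borromean rings this is $M$.

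Each component of $L$ contributes a block of size four to the linking matrix. The block has determinant $4$, two positive eigenvalues and two negative eigenvalues.

\section{The finite sum at a root of unity}\label{sec:sum}

Fix an odd prime $p$ and put $\zeta=e^{2\pi\ii/p}$. In finite formulas $q=\zeta$, and $q^\alpha$ means $\zeta^{\alpha\bmod p}$ for $\alpha\in\Z_{(p)}$. The colors are the dimensions in $C=\{1,3,\dots,p-2\}$. The colored Jones polynomial $J_L$ takes the value $[n]=\{n\}/\{1\}$ on the unknot. A unit of framing on a component of color $n$ contributes $q^{(n^2-1)/4}$. A meridian circle of color $m$ contributes $[mn]/[n]$.

Let $Y$ be surgery on a framed link $L$ whose linking matrix has $\sigma_\pm$ eigenvalues of each sign. Its $\mathrm{SO}(3)$ invariant~\cite{KM} is
\[
 \tau_p(Y)=c_+^{-\sigma_+}c_-^{-\sigma_-}\sum_{n_i\in C}J_L(n_1,n_2,\dots)\prod_i[n_i],
 \qquad c_\pm=\sum_{n\in C}[n]^2q^{\pm(n^2-1)/4}.
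\]
Ohtsuki's theorem~\cite{Oht} characterizes $\tau_Y$ as follows. For each $d$ and all large $p$, the truncation of $\tau_Y$ modulo $(q-1)^d$ is congruent to $\bigl(\frac{|H_1(Y)|}p\bigr)\tau_p(Y)$ in
\[
 \Z_{(p)}[\zeta]/(\zeta-1)^d=\mathbb F_p[q]/(q-1)^d .
\]
The Legendre symbol is $1$ in all our examples.

For $j<p$ the residue of $\binom\alpha j$ modulo $p$ depends only on that of $\alpha$. We can therefore use the theorem in the following form. Let $E$ be a rational function over $\Q$ of a fixed root of $q$, regular where that root is $1$. If $\tau_p(Y)\equiv E(\zeta)$ modulo $(\zeta-1)^d$ for all large $p$, then $\tau_Y\equiv E$ modulo $(q-1)^d$.

\subsection{The sum over a meridian circle}

For a unit $f$ of $\Z_{(p)}$ put $\gamma_f=\sum_{m\bmod p}q^{fm^2/4}$. Then $\gamma_f=(\frac fp)\gamma_1$ and $\gamma_f\gamma_{-f}=p$. Completing the square gives
\begin{equation}\label{eq:gauss}
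 \sum_{m\bmod p}q^{fm^2/4+cm/2}=\gamma_fq^{-c^2/(4f)} .
\end{equation}
The set $C$ represents the nonzero residues modulo sign. An even function on $\Z/p$ that vanishes at $0$ thus has half of its total sum on $C$. Expanding $\{m\}\{mu\}$ and using~\eqref{eq:gauss}, we find that a meridian circle of framing $f$ on a component of color $u$ contributes
\begin{equation}\label{eq:meridian}
 G_f(u)=\sum_{m\in C}[m]\,q^{f(m^2-1)/4}\frac{[mu]}{[u]}
 =-\gamma_f\,q^{-f/4-(u^2+1)/(4f)}\frac{\{u/f\}}{\{1\}\{u\}} .
\end{equation}
In particular $c_\pm=G_{\pm1}(1)=\mp\gamma_{\pm1}q^{\mp3/4}/\{1\}$, and $c_+c_-=-p/\{1\}^2$.

\subsection{Removing the Klein bottles}

For $y^p=1$, summing a geometric progression gives
\begin{equation}\label{eq:alt}
 \sum_{n\in C}(y^n-y^{-n})=\sum_{j=1}^{p-1}(-1)^{j-1}y^j=\frac{y-1}{y+1}.
\end{equation}
The next formula is a form of the known cross-cap rule for Seifert spaces~\cite{Han}. We derive it from the diagram.

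\begin{proposition}\label{prop:cap}
We have $\tau_p(M_L)=\sum_{n_i\in C}J_L(n_1,n_2,\dots)$.
\end{proposition}
\begin{proof}
Consider one component of $L$, of color $n$. Its weight, its three added circles and its share of the normalization multiply $J_L$ by
\[
 w(n)=\frac1{(c_+c_-)^2}\sum_{u\in C}[u][nu]\,G_2(u)G_{-2}(u).
\]
By~\eqref{eq:meridian}, $G_2(u)G_{-2}(u)=c_+c_-\{u/2\}^2/\{u\}^2$. With $y=q^{u/2}$ this gives
\[
 w(n)=-\frac1p\sum_{u\in C}\frac{\{nu\}\{u/2\}^2}{\{u\}}
 =-\frac1{2p}\sum_{y^p=1}(y^n-y^{-n})\frac{y-1}{y+1}.
\]
Insert the middle expression of~\eqref{eq:alt}. The term $y^n$ selects the even index $j=p-n$ and contributes $-p$. The term $-y^{-n}$ selects the odd index $j=n$ and also contributes $-p$. Hence $w(n)=1$.
\end{proof}

\subsection{The Borromean series}

Put
\[
 P_k(n)=\prod_{j=-k}^k\{n+j\},\qquad \qb{n+k}{2k+1}=\frac{P_k(n)}{\{2k+1\}!}.
\]
Habiro's formula for the Borromean rings~\cite[Section~14]{Hab} is
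\begin{equation}\label{eq:habiro}
 J(n_1,n_2,n_3)=\sum_{k\ge0}(-1)^k\frac{(\{k\}!)^2\{2k+1\}!}{\{1\}}
 \prod_{i=1}^3\qb{n_i+k}{2k+1}.
\end{equation}
The binomial coefficients are Laurent polynomials in $q^{1/2}$. Hence only the terms with $2k+1<p$ survive at $q=\zeta$.

\begin{lemma}\label{lem:abel}
For $2k+1<p$ we have $\sum_{n\in C}\qb{n+k}{2k+1}=(-1)^k/\Omega_k$.
\end{lemma}
\begin{proof}
As a function of $n$, the product $P_k(n)$ is a finite linear combination of differences $y^n-y^{-n}$, where $y$ is a power of $q^{1/2}$. The rational function $\sum_{n\ge1}(y^n-y^{-n})z^n$ has the value $(1-y)/(1+y)$ at $z=-1$. By~\eqref{eq:alt}, the sum over $C$ is therefore the negative of the value of the generating function at $z=-1$. The $q$-binomial series gives that generating function:
\[
 \sum_{n\ge1}\qb{n+k}{2k+1}z^n
 =\frac{z^{k+1}}{\prod_{j=0}^k(1-zq^{j+1/2})(1-zq^{-j-1/2})}.
\]
At $z=-1$ its denominator is $\Omega_k$.
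\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Combine Proposition~\ref{prop:cap}, equation~\eqref{eq:habiro} and Lemma~\ref{lem:abel}. The four signs $(-1)^k$ cancel, leaving
\[
 \tau_p(M)=\sum_{2k+1<p}\frac{(\{k\}!)^2\{2k+1\}!}{\{1\}\,\Omega_k^3}.
\]
Since $\Omega_k\equiv4^{k+1}$ modulo $\zeta-1$, it is a unit of $\Z_{(p)}[\zeta]$. The $k$th term is thus divisible by $(\zeta-1)^{4k}$. As a function of $q$, it vanishes to order $4k$ at $1$. Ohtsuki's theorem, applied to each partial sum, gives~\eqref{eq:series}.
\end{proof}

\section{Positivity and the radius of convergence}\label{sec:radius}

Put $h=\ii\theta$, and let $T_k(\theta)$ be the $k$th term of~\eqref{eq:series}. Then
\begin{equation}\label{eq:T}
 T_k(\theta)=\frac1{(2\cos(\theta/4))^6}\prod_{j=1}^k r_j(\theta),\qquad
 r_j(\theta)=\frac{\sin^2(j\theta/2)\,\sin(j\theta)\,\sin((j+\frac12)\theta)}
 {4\cos^6((j+\frac12)\theta/2)} .
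\end{equation}
The function $T_k$ is even and holomorphic for $|\theta|<\pi/(k+\frac12)$. Write
\[
 T_k(\theta)=\sum_{n\ge4k}t_{k,n}\theta^n,\qquad A_n=\sum_{k\le n/4}t_{k,n}.
\]
Thus $\B\tau_M(\ii\eta)=\sum_nA_n\eta^n/n!$.

\subsection{The signs of the coefficients}

\begin{lemma}\label{lem:positive}
All $t_{k,n}$ are nonnegative.
\end{lemma}
\begin{proof}
The product formula for the sine gives $\log(x/\sin x)=\sum_{m\ge1}c_mx^{2m}$ with $c_m>0$. The double-angle formula then gives
\[
 -\log\cos(x/2)=\sum_{m\ge1}c_m(1-4^{-m})x^{2m}.
\]
Put $y=j+\frac12$. The leading term of $r_j$ is $j^3y\theta^4/16$. In the logarithm of the quotient of $r_j$ by this term, the coefficient of $\theta^{2m}$ is
\[
 c_m\bigl(6(1-4^{-m})y^{2m}-(2\cdot4^{-m}+1)j^{2m}-y^{2m}\bigr)
 \ge c_m(4-8\cdot4^{-m})\,y^{2m}>0 .
\]
Exponentiation shows that $r_j$ has nonnegative coefficients. The first factor in~\eqref{eq:T} has them as well.
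\end{proof}

\subsection{The size of one term}

The limiting ratio of successive terms is $\tan^4(x/2)$, where $x=k\theta$. The same ratio governs the Kashaev invariant of the Borromean rings, whose growth was determined by Garoufalidis and L\^e~\cite{GL}. For $0<x<\pi$ put
\[
 \phi(x)=\frac4x\int_0^x\log\tan(u/2)\,du .
\]

\begin{lemma}\label{lem:size}
For fixed $0<x<\pi$ we have $\log T_k(x/k)=k\phi(x)+O(\log k)$ as $k\to\infty$.
\end{lemma}
\begin{proof}
With $\theta=x/k$ and $1\le j\le k$,
\[
 \frac{r_j(\theta)}{\tan^4(j\theta/2)}
 =\frac{\sin((j+\frac12)\theta)}{\sin(j\theta)}
 \left(\frac{\cos(j\theta/2)}{\cos((j+\frac12)\theta/2)}\right)^6 .
\]
For large $k$ the angles $(j+\frac12)\theta$ stay a fixed distance below $\pi$. The logarithm of this ratio is therefore $O(1/j)$, uniformly in $j$, and these errors sum to $O(\log k)$. The function $\log\tan(u/2)$ is increasing and has a logarithmic singularity at $0$. Comparison of sum and integral gives $\sum_{j\le k}4\log\tan(j\theta/2)=k\phi(x)+O(\log k)$.
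\end{proof}

The ratio equals one at $x_0=\pi/2$. Put $V=8G$ and $v=V/x_0$. Since $\int_0^{\pi/4}\log\tan u\,du=-G$, we have
\begin{equation}\label{eq:critical}
 \phi(x_0)=-v,\qquad x_0\phi'(x_0)=4\log\tan(x_0/2)-\phi(x_0)=v .
\end{equation}

\subsection{The growth of the coefficients}

\begin{proposition}\label{prop:growth}
We have $\limsup_n(A_n/n!)^{1/n}=1/V$.
\end{proposition}
\begin{proof}
Put $\theta_k=x_0/k$ for $k\ge1$. This point lies in the disk of convergence of $T_k$.

\emph{1. The upper bound.} Lemmas~\ref{lem:positive} and~\ref{lem:size} give a constant $c$ such that, for all $k\ge1$ and all $n$,
\[
 t_{k,n}\le T_k(\theta_k)\,\theta_k^{-n}
 \le c\,k^c\,e^{-Vk/x_0}(k/x_0)^n\le c\,k^c\Bigl(\frac n{eV}\Bigr)^n .
\]
The last step maximizes $y^ne^{-Vy}$ over $y>0$. The coefficients $t_{0,n}$ are bounded, and only $k\le n/4$ contributes to $A_n$. Stirling's formula shows that the upper limit is at most $1/V$.

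\emph{2. Concentration of one term.} Fix $\varepsilon>0$. For small $s>0$, positivity and Lemma~\ref{lem:size} give
\[
 \frac1{T_k(\theta_k)}\sum_{n>(v+\varepsilon)k}t_{k,n}\theta_k^n
 \le e^{-s(v+\varepsilon)k}\,\frac{T_k(e^s\theta_k)}{T_k(\theta_k)}
 =e^{k(\phi(e^sx_0)-\phi(x_0)-s(v+\varepsilon))+O(\log k)} .
\]
By~\eqref{eq:critical}, the coefficient of $k$ in the exponent is $-s\varepsilon+O(s^2)$. It is negative for small $s$, so the left side tends to zero. Using $e^{-s}$ in place of $e^s$ gives the same conclusion for the terms with $n<(v-\varepsilon)k$. For large $k$, at least half of $T_k(\theta_k)$ therefore comes from the $O(k)$ indices with $|n-vk|\le\varepsilon k$.

\emph{3. The lower bound.} Let $\varepsilon$ tend to zero slowly with $k$. Step 2 provides integers $n_k=vk+o(k)$ with $t_{k,n_k}\theta_k^{n_k}\ge e^{-vk-o(k)}$. Since $k/x_0=vk/V$, another use of positivity gives
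\[
 A_{n_k}\ge t_{k,n_k}\ge e^{-vk-o(k)}\Bigl(\frac{vk}V\Bigr)^{n_k}
 =\Bigl(\frac{n_k}{eV}\Bigr)^{n_k}e^{o(n_k)} .
\]
The upper limit is therefore at least $1/V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The series $\B\tau_M(\ii\eta)=\sum A_n\eta^n/n!$ has nonnegative coefficients and radius of convergence $V$. By Pringsheim's theorem it is singular at $\eta=V$. It is even, so it is also singular at $\eta=-V$.
\end{proof}

\section{Classical exclusion}\label{sec:classical}

\subsection{The two boundary relations}

\begin{lemma}\label{lem:N}
Let $\rho\colon\pi_1(N)\to\SL$. If its image is abelian, then $\rho(ab)=\pm I$. Otherwise $\rho(a^2)=\rho(b^2)=-I$.
\end{lemma}
\begin{proof}
In the abelian case $\rho(ab)^2=\rho(a^2b^2)=I$, and $\pm I$ are the only square roots of $I$ in $\SL$. In general $a^2=b^{-2}$ is central. A nonscalar matrix has an abelian centralizer, so in the nonabelian case $\rho(a^2)=\pm I$. The value $I$ would make $\rho(a)$ scalar and the image abelian.
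\end{proof}

The group $\pi_1(X)$ is generated by $\mu_1,\mu_2,\mu_3$. With the standard base paths and indices modulo three, the longitudes are
\begin{equation}\label{eq:long}
 \lambda_i=[\mu_{i+1},\mu_{i+2}^{-1}].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Let $\rho\colon\pi_1(M)\to\SL$.

\emph{1. A central meridian.} Suppose $\rho(\mu_1)=\pm I$. Then $\rho(\lambda_2)=\rho(\lambda_3)=I$ by~\eqref{eq:long}. Lemma~\ref{lem:N} and~\eqref{eq:glue} force $\rho(\mu_2)$ and $\rho(\mu_3)$ to be central, so $\rho(\lambda_1)=I$ too. Thus $\rho(a_i)^2=\rho(b_i)^2=I$ for every $i$, and the image of $\rho$ lies in $\{\pm I\}$. The same argument applies to the other two meridians.

\emph{2. No central meridian.} Now Lemma~\ref{lem:N} gives $\rho(\lambda_i)=-I$ for every $i$. By~\eqref{eq:long} the three matrices $\rho(\mu_i)$ anticommute in pairs. Each has trace zero and square $-I$. The first two generate a quaternion group $Q_8$. The third anticommutes with both, so it is their product up to sign. Hence $\rho(\pi_1X)=Q_8$.

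Fix this restriction and put $m_i=\rho(a_ib_i)$, a noncentral element of $Q_8$. An extension over the $i$th copy of $N$ is a choice of $\alpha=\rho(a_i)$ with $\alpha^2=(\alpha^{-1}m_i)^2=-I$. Equivalently, $\tr\alpha=\tr(\alpha^{-1}m_i)=0$. In a basis that diagonalizes $m_i$, these are the antidiagonal matrices of determinant one. They form a connected set, which contains the elements of $Q_8$ that anticommute with $m_i$. The three choices are independent. Thus $\rho$ deforms to a representation into $Q_8$.

In both cases $8\cs(\rho)=0$, which gives $\Lambda(M)\subset\frac{\pi^2}2\Z$.
\end{proof}

The segment from $0$ to $8\ii G$ meets $\Lambda(M)$ only at $0$, and $\B\tau_M$ does not continue to its endpoint. This completes the proof of Theorem~\ref{thm:main}.

\subsection{The holonomy that does not extend}\label{sec:ghost}

Lift the complete hyperbolic structure on $X$ to $\SL$ with $\tr\mu_i=2$. Each longitude is parabolic, and is the commutator of two matrices with no common fixed point. Its trace is therefore $-2$. On $N$, take
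\[
 a\longmapsto\begin{pmatrix}\ii&0\\0&-\ii\end{pmatrix},\qquad
 ab\longmapsto\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]
Both $a^2$ and $b^2$ map to $-I$, so this defines a representation. On each gluing torus the two sides have meridian eigenvalue $1$ and longitude eigenvalue $-1$. Their boundary characters agree. The representations do not glue, since the longitude is central on one side and parabolic on the other. The singularities of Theorem~\ref{thm:main} carry the volume of this unglued configuration.

\section{Integral homology spheres}\label{sec:zhs}

Let $K$ be the trefoil. By Lemma~\ref{lem:pieces}, $Y_r$ is the union of the exterior of $K$ and $W=W(r,-r-1)$. Its linking matrix has determinant $1$, with $\sigma_+=1$ and $\sigma_-=2$. Here the unexpected singularity is not the nearest one. We find it in the jump across the first cut.

\subsection{A Gaussian average}

We follow the Laplace transform method of~\cite{BBL}. Put $j_K(n)=J_K(n)/[n]$. Habiro's cyclotomic expansion~\cite{Hab} has the form
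\begin{equation}\label{eq:cyclo}
 j_K(n)=\sum_{k\ge0}C_k(q)\prod_{j=1}^k\{n+j\}\{n-j\},\qquad C_k\in\Z[q^{\pm1}].
\end{equation}
With $x=nh/2$, it defines a formal series in $x$ and $h$. For one chirality of the trefoil, which we now fix, the Gaussian formula for torus knots~\cite{Roz,KT} reads
\begin{equation}\label{eq:trefoil}
 2\sinh(x)\,j_K=e^{23h/24}\exp\Bigl(\frac h{24}\partial_x^2\Bigr)f(x),
 \qquad f(x)=\frac{\sinh2x}{\cosh3x}.
\end{equation}

Apply~\eqref{eq:meridian} to the two meridian circles. Together they change the framing weight of $K$ to $q^{-n^2/(4R)}$. By~\eqref{eq:gauss}, the remaining sum over $n$ acts, apart from $\gamma_{-1/R}$, as the linear map
\[
 \mathcal L\colon\ q^{cn/2}=e^{cx}\longmapsto q^{Rc^2/4}.
\]
The Gauss sums cancel, since $\gamma_r\gamma_{-r-1}\gamma_{-1/R}=\gamma_1\gamma_{-1}^2$. Truncating~\eqref{eq:cyclo} at $k<p$, we obtain
\begin{equation}\label{eq:laplace}
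 \tau_p(Y_r)=\frac{q^{-1/2-1/(4R)}}{2\{1\}}\,
 \mathcal L\bigl(j_K(n)\,\{n/r\}\{n/(r+1)\}\bigr).
\end{equation}

On formal series, $\mathcal L$ is $\exp(\frac{Rh}4\partial_x^2)$ followed by evaluation at $x=0$. The $k$th term of the argument of $\mathcal L$ has order at least $2k+2$ in $(x,h)$. Its image is an integral Laurent polynomial in $q^{1/(4R)}$ that vanishes to order at least $k+1$ at $1$. At $q=\zeta$ this image is therefore divisible by $(\zeta-1)^{k+1}$. By Ohtsuki's theorem, the right side of~\eqref{eq:laplace}, read as a formal series, is $\tau_{Y_r}$.

Insert~\eqref{eq:trefoil}. Up to a nonzero convergent factor, $\tau_{Y_r}$ becomes
\[
 \Psi=\mathbb E\bigl[f(x+z)g(x)\bigr],\qquad
 g(x)=\frac{2\sinh(x/r)\sinh(x/(r+1))}{\sinh x}.
\]
Here $x$ and $z$ are independent centered Gaussian variables of variances $Rh/2$ and $h/12$, and the average is taken term by term. By Lemma~\ref{lem:unit} it suffices to study $\B\Psi$.

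Put
\[
 \sigma^2=R+\tfrac16,\qquad \beta=\frac{6R}{6R+1},\qquad \kappa^2=\frac R{6R+1}.
\]
Then $y=x+z$ and $x-\beta y$ are independent, with variances $\sigma^2h/2$ and $\kappa^2h/2$. A standard Gaussian vector in the plane has $2n$th radial moment $2^nn!$. Passing to polar coordinates therefore cancels the factorial in the Borel transform:
\begin{equation}\label{eq:circle}
 \B\Psi(\xi)=\frac1{2\pi}\int_0^{2\pi}
 f\bigl(\sigma\sqrt\xi\cos\psi\bigr)\,
 g\bigl(\beta\sigma\sqrt\xi\cos\psi+\kappa\sqrt\xi\sin\psi\bigr)\,d\psi .
\end{equation}

\subsection{The jump across the first cut}

The functions $f$ and $g$ are odd, and their poles are simple and purely imaginary. The poles of $f$ nearest the origin are $\pm\pi\ii/6$, followed by $\pm5\pi\ii/6$. The poles of $g$ lie in $\pi\ii\Z\setminus\{0\}$ and include $\pi\ii$. Set
\[
 \xi_1=-\frac{\pi^2}{36\sigma^2}=-\frac{\pi^2}{6(6R+1)},\qquad
 x_1=\frac{\beta\pi\ii}6=\frac{\pi\ii R}{6R+1}.
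\]

\begin{lemma}\label{lem:jump}
The function $\B\Psi$ is holomorphic on $\C\setminus(-\infty,\xi_1]$. It continues across $(9\xi_1,\xi_1)$ from either side. The two continuations differ by a nonzero constant multiple of
\[
 D(\xi)=\frac{g(x_1+\kappa w)+g(x_1-\kappa w)}w,\qquad w=\sqrt{\xi-\xi_1}.
\]
\end{lemma}
\begin{proof}
Both arguments in~\eqref{eq:circle} are real multiples of $\sqrt\xi$. They have modulus at most $\sigma|\xi|^{1/2}$, because $\beta^2\sigma^2+\kappa^2=R<\sigma^2$. They miss the poles if $\xi$ is not negative real, and also if $|\xi|<|\xi_1|$. This proves the first statement.

For $9\xi_1<\xi<\xi_1$ both arguments have modulus less than $\pi/2$. Only the poles $\pm\pi\ii/6$ of $f$ meet the contour. They do so at four distinct points $\pm\psi_0$ and $\pi\pm\psi_0$, where $\sigma\sqrt\xi\cos\psi_0=\pi\ii/6$. Indenting the contour continues the integral across the interval.

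For nearby nonreal $\xi$, the points $\psi_0$ and $-\psi_0$ lie on opposite sides of the real axis. They change sides as $\xi$ crosses the interval. Their contribution to the jump is thus a nonzero multiple of the difference of their residues. Choose $w=\sqrt\xi\sin\psi_0$, so that $w^2=\xi-\xi_1$. The residue of the integrand at $\pm\psi_0$ is
\[
 \mp\,\frac{g(x_1\pm\kappa w)}{\sigma w}\operatorname*{Res}_{y=\pi\ii/6}f(y).
\]
The integrand has period $\pi$, so the other pair of points makes the same contribution.
\end{proof}

For $\xi$ in the upper half-plane, $w$ has nonzero real part, so $D$ is holomorphic there. The argument $x_1+\kappa w$ reaches the pole $\pi\ii$ at
\[
 \xi_1+\frac{(\pi\ii-x_1)^2}{\kappa^2}
 =-\pi^2\,\frac{R+6(5R+1)^2}{6R(6R+1)}
 =-\pi^2\Bigl(\frac{25}6+\frac1R\Bigr)=\xi_* .
\]
At this point the other argument is $2x_1-\pi\ii$. It is not in $\pi\ii\Z$, since $0<2R/(6R+1)<1$. Hence $D$ has a pole at $\xi_*$.

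We now have two branches of $\B\Psi$ on the upper half-plane. One is the principal branch. The other is reached from below across $(9\xi_1,\xi_1)$. Their difference has a pole at $\xi_*$, so at least one of them is singular there.

The jump is nonzero arbitrarily near $\xi_1$. The radius of convergence of $\B\tau_{Y_r}$ is therefore $|\xi_1|$, which distinguishes the manifolds $Y_r$.

\subsection{The flat connections}

\begin{proof}[Proof of Theorem~\ref{thm:zhs}]
It remains to bound the denominators of the Chern--Simons invariants. Let $\rho\colon\pi_1(Y_r)\to\SL$, and use the presentation of $\pi_1(W)$ in Lemma~\ref{lem:pieces}.

Suppose the restriction to $W$ is nonabelian. Then the central element $t=\mu$ maps to $\pm I$. The meridian normally generates the trefoil group, so this group has central image and $\rho(\lambda)=I$. Thus $\rho(ab)=I$ and the restriction to $W$ is abelian, a contradiction.

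The group $H_1(W)$ is infinite cyclic, generated by $\lambda$, with $\mu=R\lambda$. Collapsing $W$ onto a solid torus gives a degree-one map from $Y_r$ to the $-1/R$ surgery on $K$. Since $\rho$ is abelian on $W$, it factors through this map. The surgered manifold is a Brieskorn sphere $\Sigma(2,3,s)$, up to orientation, with $s=6R+1$ or $6R-1$. Its flat $\SL$ connections have Chern--Simons invariants in $\frac1{24s}\Z/\Z$~\cite{AM}. This proves the stated bound.

If a prime $\ell\ge5$ divides $R$, it does not divide $24(36R^2-1)$. It does divide the denominator of $25/24+1/(4R)$. Hence $\xi_*\notin\Lambda(Y_r)$. The set $\Lambda(Y_r)$ is real and discrete, so both branches above can be reached along paths that avoid it. One of them does not continue to $\xi_*$, and Conjecture~\ref{conj} fails.
\end{proof}

\section{Scope and questions}

The two theorems disprove the predicted location of the Borel singularities for closed manifolds. They do not contradict continuation outside some larger discrete set. We have not treated the versions of the conjectures in~\cite{Gar} for knots or for the nonperturbative generating series.

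\emph{The set of critical values.} Section~\ref{sec:ghost} suggests a larger set to replace $\Lambda(Y)$. Take a representation on each JSJ piece, and require only that the characters agree on the gluing tori. Do the Chern--Simons values of these configurations account for all the singularities?

\emph{Hyperbolic manifolds.} Our examples contain essential tori, and the failure occurs along them. Does Conjecture~\ref{conj} hold for closed hyperbolic manifolds? The method here needs a sum with one summation index or a Gaussian integral, and we have neither for a hyperbolic candidate.

\appendix
\section{Exact arithmetic checks}

The proofs use no machine computation. The following identities check the normalizations by hand.

At $p=5$ the colors are $1$ and $3$, with $[4]=-1$ and $\{5\}=0$. Summing~\eqref{eq:habiro} directly gives $(1+[3])^3+\{1\}^2\{2\}\{3\}$. Here $\Omega_0=(1+[3])^{-1}$ and $\Omega_1=1$, so this agrees with the first two terms of~\eqref{eq:series}. The constant term of~\eqref{eq:series} is $1/64=1/|H_1(M)|$, as it should be.

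If $K$ is replaced by the unknot, then $Y_r$ becomes $S^3$. In this case
\[
 \mathcal L\bigl(\{n/r\}\{n/(r+1)\}\bigr)=2q^{1/(4R)}(q-1),
\]
and~\eqref{eq:laplace} equals $1$. Finally, \eqref{eq:trefoil} gives $j_K=1-(n^2-1)h^2+O(h^3)$, the expansion for a trefoil.

\end{document}
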